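\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\In}{\mathsf{in}}
\newcommand{\Out}{\mathsf{out}}
\newcommand{\back}{\mathrm{back}}
\newcommand{\cI}{\mathcal{I}}

\title{Asymmetric TSP in Planar Digraphs:\\ An Approximation Scheme via Steiner Hubs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The asymmetric traveling salesman problem (ATSP) asks for a cheapest closed walk through all vertices of a weighted digraph. Undirected planar graphs have had approximation schemes since the 1990s. For planar digraphs, only constant-factor approximations were known.

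We give a quasi-polynomial time approximation scheme for ATSP in planar digraphs with arbitrary nonnegative costs. It finds a $(1+\eps)$-approximate tour in expected time $2^{\poly(\log n/\eps)}$.

A recursion in the planar dual first finds a circulation that is fractional only near a cheap set of faces. To round it, we use an idea from the Steiner DAG covers of Bhore et al.\ (2026): a walk through a hub can be made to respect a given order by inserting Steiner copies of the hub. The result is an almost acyclic flow network in which no integral circulation produces a subtour.
\end{abstract}

\tableofcontents

\section{Introduction}

The traveling salesman problem has long been a testing ground for approximation schemes in planar graphs. Formally, a \emph{tour} of a weighted graph or digraph is a closed walk that visits every vertex, and the goal is to find a cheapest tour. For undirected planar graphs, Grigni, Koutsoupias, and Papadimitriou~\cite{GKP95} gave a $(1+\eps)$-approximation in the unweighted case. Arora, Grigni, Karger, Klein, and Woloszyn~\cite{AGKKW98} handled arbitrary weights, and Klein~\cite{Kle08} reduced the running time to linear for fixed $\eps$.

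The directed problem, ATSP, has been much more resistant. For almost thirty years the best ratio was logarithmic~\cite{FGM82}. Oveis Gharan and Saberi~\cite{OS11} obtained the ratio $22.5+o(1)$ for planar digraphs. Svensson, Tarnawski, and V\'egh~\cite{STV20} later obtained a constant for all digraphs, which has since been lowered several times; see Traub and Vygen~\cite{TV22,TV24}. General digraphs have no approximation scheme unless $\mathrm{P}=\mathrm{NP}$~\cite{KLS15}. For planar digraphs we know of neither such a hardness result nor an approximation scheme, even in quasi-polynomial time.

Recently, Bhore, Chang, Conroy, Filtser, Oh, Wein, and Zheng~\cite{BCC26} showed that planar and bounded-treewidth digraphs are covered by two sparse DAGs once Steiner vertices are allowed. They fix a linear order of the vertices and insert Steiner copies of a center $x$ into it, so that walks through $x$ can move forward wherever $x$ itself lies. Different centers receive different copies. The union over all centers is therefore acyclic and underestimates no distance. Their aim was to represent distances. We use the same idea to round flows, since a flow in an acyclic network cannot contain a subtour.

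\subsection{Our Setting: Tours in Planar Digraphs}

The undirected schemes repair a tour near a separator by walking back and forth along the separator. This is impossible in a digraph. A directed tour may consist of many parallel strands that cannot turn around, and picking up one missed vertex may cost as much as a whole new strand. Thus even a tiny error at a separator may have no cheap local repair. This leads to the question we study:

\begin{quote}
\emph{Can ATSP in planar digraphs be approximated within a factor arbitrarily close to $1$?}
\end{quote}

We show that it can, in quasi-polynomial time. Errors are repaired globally: we scale a fractional solution by $1+\eps$ and use the extra flow wherever it is needed.

\subsection{Our Results}

Table~\ref{tab:results} compares our result with earlier work.

\begin{table}[h]
\centering\small
\begin{tabular}{|llll|}
\hline
Family & Ratio & Time & Ref.\\ \hline
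General digraphs & $O(1)$ & polynomial & \cite{STV20,TV22,TV24}\\
General digraphs & $<75/74$ & NP-hard & \cite{KLS15}\\ \hline
Undirected planar graphs & $1+\eps$ & linear for fixed $\eps$ & \cite{Kle08}\\ \hline
Planar digraphs & $22.5+o(1)$ & polynomial & \cite{OS11}\\
Planar digraphs & $1+\eps$ & $2^{\poly(\log n/\eps)}$ & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Approximating the cheapest tour. Our algorithm is always correct, and its time bound holds in expectation.}
\label{tab:results}
\end{table}

In particular, planar ATSP is not APX-hard unless NP has zero-error quasi-polynomial time algorithms. The proof has two parts.

\paragraph*{Rounding.} Theorem~\ref{thm:round} rounds a fractional tour whose connectivity is certified by edges of value at least $1$, except at a set $A$ of faces. It loses a polylogarithmic factor on the cost near $A$, and only a factor $1+O(\eps)$ on the rest. This is where the Steiner copies are used.

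\paragraph*{Recursion.} Theorem~\ref{thm:main} finds such a fractional tour with little cost near $A$. A planar circulation is the gradient of a potential on the faces. We guess the potential of an optimal tour along a separator of the dual, exactly on a small part and approximately elsewhere. We then interpolate between the recursive solutions, and $A$ is the region where we interpolate.

\subsection{Related Work}

\paragraph*{Optimization in planar digraphs.} Thorup's path separators~\cite{Tho04} have given polylogarithmic approximations for directed cut problems~\cite{KS21} and directed Steiner problems~\cite{FM23,CJKZZ24}. The constant factor for planar ATSP extends to nearly-embeddable digraphs~\cite{MSS16}.

\paragraph*{Acyclic flows.} Friggstad, Salavatipour, and Svitkina~\cite{FSS13} scale and round acyclic flows for path versions of ATSP. Friggstad~\cite{Fri13} does so while increasing the number of paths by only a factor $1+\eps$. These are the closest precedents of our rounding. Ordering the vertices by nested low-diameter decompositions comes from work on DAG covers~\cite{AHW25,Fil26}.

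\paragraph*{Separators.} Face potentials go back to Hassin~\cite{Has81}. Guessing along a separator at limited resolution follows Arora~\cite{Aro98}, and our separators are a variant of the Voronoi separators of Marx and Pilipczuk~\cite{MP22}. Our search for a suitable metric follows the round-or-cut method~\cite{CFLP00}.

\section{Preliminaries}

Let $G=(V,E,c)$ be a strongly connected plane digraph with $n$ vertices, and let $d_G$ denote its distances. For $x\in\mathbb{R}^E$ and $F\subseteq E$, we write $c(x)=\sum_e c(e)x_e$ and $x(F)=\sum_{e\in F}x_e$. The vector $x|_F$ agrees with $x$ on $F$ and is zero elsewhere. The edges leaving and entering a vertex set $S$ are $\delta^+(S)$ and $\delta^-(S)$. Circulations are nonnegative unless we call them \emph{signed}. We identify a tour with an integral circulation whose support is connected and spanning. Connectivity ignores directions unless it is called strong.

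We assume $1/n\le\eps\le1/2$, since for smaller $\eps$ an exact $2^{O(n)}$-time algorithm is fast enough. Let $D\le\OPT$ be the largest distance; we may assume $D>0$. Delete loops, edges of cost above $D$, and all but a cheapest edge from each vertex to each other vertex. Then $|E|\le6n$. Some optimal tour consists of $n$ simple paths, so it traverses at most $n^2$ edges. Replacing $c(e)$ by $\lfloor n^2c(e)/(\eps D)\rfloor+1$ therefore loses only a factor $1+\eps$. From now on, costs are integers in $[1,n^3+1]$.

\paragraph*{Duality.} The dual $G^*$ has the faces as vertices, and each edge is directed from the face on its right to the face on its left. A \emph{potential} is a function $h$ on the dual vertices, with gradient $\nabla h(e)=h(\mathrm{head}(e))-h(\mathrm{tail}(e))$. The signed circulations of $G$ are exactly the gradients. Some optimal tour is the gradient of an integral potential with values in $[0,n^2]$.

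Paths and cycles of the dual always ignore directions. A vector $z\ge0$ gives lengths to the dual edges, and $d_z$ is the resulting distance. For a set $X$ of dual vertices, $E(X)$ is the set of edges with an endpoint in $X$.

The minimal cuts of $G$ are exactly the cycles of $G^*$. Hence, if every dual cycle has length at least $2$ under a circulation $z$, then $z(\delta^+(S))=z(\delta^-(S))\ge1$ for all $\emptyset\ne S\subsetneq V$. Every tour has this property.

\section{Rounding with Steiner Hubs}

In this section we prove the following rounding theorem.

\begin{theorem}\label{thm:round}
There are integers $\beta,R=\poly(\log n/\eps)$ with the following property. Let $z$ be a rational circulation in $G$ and let $A$ be a set of faces, such that
\begin{itemize}
\item[(R1)] every dual cycle has $z$-length at least $2$, and
\item[(R2)] every dual cycle that avoids $A$ contains an edge $e$ with $z_e\ge1$.
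\end{itemize}
Let $N=\{v\in V(G^*):d_z(v,A)\le R\}$. Then a tour of cost at most $(1+13\eps)\,c(z)+\beta\,c(z|_{E(N)})$ can be found in expected polynomial time.
\end{theorem}

\paragraph*{Ordering the vertices.} An \emph{ordered hierarchy} is a rooted tree of vertex sets, called \emph{clusters}. The root is $V$ and the leaves are singletons. The children of a cluster partition it and are linearly ordered. Each cluster $S$ has a bound $D_S$ with $d_G(u,v)\le D_S$ for all $u,v\in S$. The set $\back(S)$ of \emph{back edges} of $S$ consists of the edges from a child of $S$ to an earlier child.

\begin{lemma}\label{lem:hier}
There are $\Lambda=O(\log n)$ and $\lambda=O(\log^3n)$ such that, given edge weights $\omega\ge0$, we can find in expected polynomial time an ordered hierarchy of height at most $\Lambda$ with
\[\sum_S D_S\,\omega(\back(S))\le\lambda\,c(\omega).\]
\end{lemma}
\begin{proof}
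We use the decomposition of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22}. Given an $n$-vertex digraph with nonnegative integer lengths $c$ and an integer $D\ge1$, it removes a random set of edges in polynomial time. Any two vertices in one strongly connected component of the remainder are at distance at most $D$ in the input. Each edge $e$ is removed with probability $O(c(e)\log^2n/D+n^{-10})$.

Let $D_V=O(n^4)$ be a power of two that bounds all distances. Given the clusters with bound $2D\ge2$, delete the edges between them and apply the decomposition with parameter $D$. The resulting strongly connected components, in topological order, are their children and have bound $D$. Clusters with bound $1$ are split into singletons in any order.

An edge $e$ is a back edge of a cluster with bound $2D$ only if it was removed at that step. This has probability $O(c(e)\log^2n/D)$, as $c(e)\ge1$ and $D=O(n^4)$. In the last step, $D_S\le c(e)$. The expected sum is therefore $O(\log^3n)\,c(\omega)$. We repeat until the sum is at most twice this bound.
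\end{proof}

Set $\eps'=\eps/(2\Lambda)$, $\beta=\lceil18\lambda/\eps'\rceil$, $W=\lceil\beta/\eps\rceil$, and $R=2W$.

\paragraph*{The backbone.} We first surround $A$ by a cheap integral circulation. Write $z=\nabla h$ and let $\phi(v)=\min\{d_z(v,A),2W\}$. Since $|\nabla\phi|\le z$, we have $0\le\nabla(h+\phi)\le2z$. For a shift $u\in[0,W)$, define the integral circulation
\[b=\nabla\Big\lfloor\frac{h+u}{W}\Big\rfloor+\nabla\Big\lfloor\frac{h+\phi+u}{W}\Big\rfloor .\]
Both summands are nonnegative. The average of $c(b)$ over $u$ is at most $3c(z)/W$. We try the $O(n)$ distinct outcomes and keep the cheapest. Let $B$ be the support of $b$.

A \emph{cell} is a component of $G^*-B$. It is \emph{active} if it contains a face of $A$. Let $M$ be the set of edges of $G^*-B$ that lie in active cells. In the primal, the components of $(V,B)$ are \emph{blocks} and the components of $(V,M\cup B)$ are \emph{zones}. A block is \emph{trivial} if it is a single vertex. Every block is strongly connected, because $b$ is a circulation.

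\begin{lemma}\label{lem:backbone}
\begin{itemize}
\item[(a)] $c(b)\le3c(z)/W$ and $M\subseteq E(N)$.
\item[(b)] Some signed circulation $f$ equals $z$ on $M$, satisfies $|f|\le W$ on $B$, and vanishes elsewhere.
\item[(c)] Let $S$ be a nonempty proper subset of a zone, and suppose that $S$ is a union of blocks. Then $z(M\cap\delta^+(S))=z(M\cap\delta^-(S))\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Both floors are constant on a cell. Thus $h$ varies by less than $W$ on a cell, and $\phi$ by less than $2W$. On an active cell we get $\phi<2W$, which proves (a).

For (b), let $g=h-\min_\Gamma h$ on each active cell $\Gamma$, and let $g=0$ on the other cells. Then $0\le g<W$, and $f=\nabla g$ is as required.

For (c), fix an active cell $\Gamma$ and let $M_\Gamma$ be its edges. In the plane graph $G-M_\Gamma$, the faces of $\Gamma$ merge into one face. All boundary edges of this face are in $B$, and all endpoints of $M_\Gamma$ lie on its boundary. The part of the boundary inside one component of $G-M_\Gamma$ is connected. So all endpoints of $M_\Gamma$ in that component belong to one block.

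Let $\hat S$ be the union of those components for which this block lies in $S$. Then $\delta^\pm(\hat S)=M_\Gamma\cap\delta^\pm(S)$. These two sets therefore have the same $z$-value, and by (R1) it is at least $1$ unless both are empty. The zone is connected and no edge of $B$ crosses $S$, so they are nonempty for some $\Gamma$. Summing over $\Gamma$ proves (c).
\end{proof}

\paragraph*{Hubs.} Apply Lemma~\ref{lem:hier} with $\omega=z|_M+b$. For each zone $K$, intersect all clusters with $K$ and discard the empty sets. Among clusters that become equal, keep only the lowest. This gives an ordered hierarchy with root $K$. From now on, clusters refer to these hierarchies, and back edges are edges of $M\cup B$. The inequality of Lemma~\ref{lem:hier} remains true when summed over all zones.

For a cluster $S$ with at least two vertices, put
\[k_S=z(M\cap\back(S)),\qquad t_S=z(M\cap\delta^+(S)).\]
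We give $S$ one of three types.
\begin{itemize}
\item $S$ is \emph{free} if it is a whole zone, or if it \emph{splits} a block, that is, contains some but not all of its vertices.
\item Otherwise, $S$ is \emph{heavy} if $k_S>\eps'$ or $\back(S)$ contains an edge of $B$.
\item Otherwise, $S$ is \emph{light}.
\end{itemize}
Lemma~\ref{lem:backbone}(c) applies to heavy and light clusters, so they have $t_S\ge1$. Choose a \emph{hub} $x_S\in S$. If $S$ splits a block, choose the hub in such a block.

For a nontrivial block $Q$, let $S_Q$ be the smallest cluster containing it. As $Q$ is strongly connected and meets several children of $S_Q$, one of its $B$-edges is a back edge of $S_Q$. Hence $S_Q$ is not light. The \emph{link} of $Q$ is a closed walk of cost at most $2D_{S_Q}$ through $x_{S_Q}$ and a vertex of $Q$.

\paragraph*{The network.} We now insert Steiner copies of the hubs into the order. The list of a singleton $\{v\}$ is just $v$. The list of any other cluster $S$ is
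\[\In(S),\quad\text{the lists of the children of $S$ in order},\quad\Out(S),\]
where $\In(S)$ and $\Out(S)$ are new copies of $x_S$. The nodes of the network are the entries in the lists of the zones. There are three kinds of arcs, none with an upper bound.
\begin{itemize}
\item A \emph{forward arc} goes from each node to each later node in the list of its zone. It stands for a shortest path between the underlying vertices and has that cost.
\item A \emph{return arc} of cost $0$ goes from $\Out(S)$ to $\In(S)$ for each free or heavy $S$.
\item Each edge $e\notin M$ is a \emph{direct arc} of cost $c(e)$ between its endpoints.
\end{itemize}
A circulation in the network is \emph{feasible} if it meets the following lower bounds.
\begin{itemize}
\item[(L1)] For each heavy $S$, at least one unit leaves $\Out(S)$ on forward arcs.
\item[(L2)] For each vertex $v$ that is a trivial block but not a whole zone, at least one unit leaves $v$ on forward arcs.
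\item[(L3)] Each edge $e\notin M\cup B$ with $z_e\ge1$ carries at least one unit.
\end{itemize}
Splitting nodes turns (L1) and (L2) into lower bounds on single arcs. So if a feasible circulation exists, a cheapest one can be chosen integral and found in polynomial time.

\begin{lemma}\label{lem:connected}
Take any feasible integral circulation, replace its arcs by the walks they stand for, and add $b$ and all links. The result is a tour.
\end{lemma}
\begin{proof}
The result is an integral circulation in $G$. We must show that it is connected and spanning.

Fix a zone $K$ with at least two vertices. Call a node in its list \emph{live} if it is an original vertex, or is $\Out(S)$ for a cluster $S$ that is not light, or carries flow. We claim that every live node other than the last node $\Out(K)$ is connected in the result to a later live node. Here nodes are identified with their underlying vertices.
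\begin{itemize}
\item A vertex of a nontrivial block $Q$ is connected to $\Out(S_Q)$ by $b$ and the link of $Q$.
\item If $S\ne K$ is free, then $x_S$ lies in a block $Q$ that $S$ splits. Hence $S_Q\supsetneq S$, and $\Out(S)$ is connected to the later node $\Out(S_Q)$ in the same way.
\item The other original vertices, and the nodes $\Out(S)$ with $S$ heavy, send flow forward by (L2) and (L1).
\item Every remaining live node carries flow and has only forward arcs leaving it.
\end{itemize}
This proves the claim, so all vertices of $K$ are connected to $x_K$.

Now consider a minimal cut of $G$, viewed as a dual cycle. If it meets $A$, it contains an edge of $M\cup B$, whose endpoints lie in one zone. Otherwise, by (R2), it contains an edge with $z_e\ge1$. This edge either lies in $M\cup B$ or is used because of (L3). In every case the result crosses the cut.
\end{proof}

It remains to exhibit a cheap fractional solution. Back edges will be rerouted through the hubs. A light cluster has no return arc, so we slightly reduce the flow inside it and use the surplus on its boundary to serve its back edges.

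\begin{lemma}\label{lem:fractional}
There is a feasible circulation of cost at most
\[(1+\eps)c(z)+2\eps W c(b)+16\sum_S D_Sk_S+2\sum_{S\text{ heavy}}D_S.\]
\end{lemma}
\begin{proof}
Let $\alpha_S=t_S/(t_S+k_S)\ge1-\eps'$ for light $S$, and let $\alpha_S=1$ for all other clusters, including singletons. Put
\[a_S=(1+\eps)\prod_{S'\supseteq S}\alpha_{S'},\qquad a_v=a_{\{v\}}.\]
Then $1\le(1+\eps)(1-\eps/2)\le a_S\le1+\eps$. No light cluster splits a block, so $a_v$ is constant on each block. For a light cluster $S$ with parent $S^+$, let $\mu_S=a_{S^+}-a_S$. Then
\begin{equation}\label{eq:surplus}
\mu_St_S=a_Sk_S.
\end{equation}

\emph{Edges of $M$.} Let $e=(p,q)\in M$, and let $S_e$ be the smallest cluster containing $p$ and $q$. Create a supply of $a_pz_e$ at $p$, and a supply of $\mu_Sz_e$ at $\Out(S)$ for each light $S$ with $p\in S\subsetneq S_e$. Symmetrically, create a demand of $a_qz_e$ at $q$, and a demand of $\mu_Sz_e$ at $\In(S)$ for each light $S$ with $q\in S\subsetneq S_e$. By telescoping, the supplies and the demands each sum to $a_{S_e}z_e$.

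If $e$ is not a back edge, send the supplies to the demands. If it is a back edge, send the supplies to $\Out(S_e)$ and serve the demands from $\In(S_e)$. Only forward arcs are used. For each free or heavy $S$, send $a_Sk_S$ units along its return arc.

Flow is now conserved at all Steiner copies. For free and heavy clusters this is ensured by the return arc. For light $S$, the node $\Out(S)$ receives $a_Sk_S$ and supplies $\mu_St_S$, and these agree by \eqref{eq:surplus}. The same holds at $\In(S)$, by the equality in Lemma~\ref{lem:backbone}(c).

For heavy $S$, the flow that starts inside the list of $S$ and belongs to edges of $M\cap\delta^+(S)$ totals $a_St_S\ge1$. All of it moves to nodes after $\Out(S)$. Treating the heavy clusters from the bottom up, detour one unit of this flow through $\Out(S)$. This gives (L1) and still uses only forward arcs.

\emph{Other edges.} Send $z_e$ along each $e\notin M\cup B$, which gives (L3). Along $e=(p,q)\in B$, send
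\[z_e+(a_p-1)f_e+\eps Wb_e,\]
with $f$ from Lemma~\ref{lem:backbone}(b). This value lies in $[0,z_e+2\eps Wb_e]$.

The net outflow at an original vertex $v$ equals the net outflow of $z+(a_v-1)f+\eps Wb$ at $v$, which is zero. If $v$ is a trivial block but not a zone, then all faces around $v$ lie in one active cell. So all edges at $v$ are in $M$, and (L2) follows from (R1).

\emph{Cost.} A portion of the flow of $e=(p,q)\in M$ visits only Steiner copies of hubs of clusters that contain $p$ or $q$. By the triangle inequality, its cost per unit is at most $c(e)$ plus $2D_S$ for each copy of $x_S$ that it visits. At most $4a_Sk_S\le8k_S$ units visit the copies of $x_S$ in this way, plus one unit if $S$ is heavy. The stated bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemma~\ref{lem:connected} to a cheapest feasible integral circulation. For heavy $S$ we have $1\le k_S/\eps'+b(\back(S))$. The links cost at most $2\sum_SD_S\,b(\back(S))$, because different blocks supply different back edges. So the links and the two sums in Lemma~\ref{lem:fractional} together cost at most
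\[\frac{18}{\eps'}\sum_SD_S\,\omega(\back(S))\le\beta\big(c(z|_M)+c(b)\big).\]
By Lemma~\ref{lem:backbone}(a) and $W\ge\beta/\eps$, we have $(2\eps W+\beta+1)\,c(b)\le12\eps\,c(z)$. Adding these bounds and using $M\subseteq E(N)$ completes the proof.
\end{proof}

\section{The Approximation Scheme}

This section proves our main result.

\begin{theorem}\label{thm:main}
Given a strongly connected $n$-vertex planar digraph with nonnegative edge costs and $\eps\in(0,1)$, a tour of cost at most $(1+\eps)\OPT$ can be found in expected time $2^{\poly(\log n/\eps)}$.
\end{theorem}

We work in the dual throughout, so vertices now correspond to faces of $G$. The integers $\beta$ and $R$ are those of Theorem~\ref{thm:round}.

\begin{definition}[Subproblem]
A \emph{subproblem} $\cI$ consists of
\begin{itemize}
\item a planar directed multigraph $H$ with positive integer edge costs $c$;
\item for each vertex, an interval in $[0,n^2]$ with integer endpoints;
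\item a set $\Pi$ of vertices, called \emph{portals}, and a number $L(p,p')\in\{0,1,2\}$ for each pair of portals.
\end{itemize}
A potential $h$ is \emph{admissible} if $\nabla h\ge0$ and its value at each vertex lies in that vertex's interval. A \emph{test} is either a cycle of $H$, with \emph{demand} $2$, or a path between distinct portals $p,p'$ with $L(p,p')\ge1$, with demand $L(p,p')$. A \emph{witness} is an integral admissible potential under whose gradient every test has length at least its demand.
\end{definition}

\begin{definition}[Solution]
Let $h$ be admissible, $z=\nabla h$, $A\subseteq V(H)$, and $\rho\in(0,1]$. Put $N=\{v:d_z(v,A)\le\rho R\}$. The pair $(h,A)$ is a \emph{$\rho$-solution} if
\begin{itemize}
\item[(S1)] every test has $z$-length at least $\rho$ times its demand;
\item[(S2)] every test that avoids $A$ contains an edge with $z_e\ge\rho$;
\item[(S3)] $N$ contains no portal.
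\end{itemize}
Its \emph{value} is $c(z)+\beta\,c(z|_{E(N)})$.
\end{definition}

These conditions can be checked in polynomial time by shortest path computations. A witness together with $A=\emptyset$ is a $\rho$-solution for every $\rho$.

\paragraph*{Parameters.} Set
\[\Delta=\lceil\log_{3/2}(6n)\rceil,\qquad\eta=\frac1{\lceil100\beta\Delta/\eps\rceil},\qquad s=\frac{24}{\eta^2}.\]
Let $r_0$ be the least multiple of $16/\eta$ that is at least $\max\{4R,8s\}/\eta$. The \emph{scales} are $r_0,2r_0,\dots,2^{J-1}r_0$, where $J=O(\log n)$ is chosen so that the last scale is at least $6n^3$. No path is longer than this under an admissible gradient.

A separator will have at most $\nu$ centers and at most $q=\Theta(\sqrt\nu)$ legs, with the constant given by Lemma~\ref{lem:sep}. It will create at most $\pi=q(1+4Jr_0)$ portals. Choose $\nu$ so that $\nu/2$ exceeds both $\Delta\pi$ and a sufficiently large constant times $q\log n/\eta$. Since $q=\Theta(\sqrt\nu)$, all these parameters except the scales can be bounded by $\poly(\log n/\eps)$.

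We prove the following by induction on $j$.

\begin{lemma}\label{lem:rec}
Let $0\le j\le\Delta$. There is a recursive procedure that takes a subproblem with at most $\min\{6n,(3/2)^j\}$ edges and at most $(\Delta-j)\pi$ portals, and returns either nothing or a $(1-\eta)^{2j}$-solution. If the subproblem has a witness $h^*$, it returns a solution of value at most $(1+16\beta\eta)^j\,c(\nabla h^*)$.
\end{lemma}

Different components of $H$ are solved independently. A component with one edge is solved by trying all integral potentials. So assume that $H$ is connected and has $m\ge2$ edges. If $H$ has a loop, there is no solution.

To \emph{guess} a quantity means to try all possibilities. The procedure checks each candidate it produces and returns a valid one of least value. It therefore suffices to analyze the guesses that are correct for a fixed witness $h^*$. Write $x^*=\nabla h^*$, and guess the integer $C=c(x^*)$.

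\paragraph*{Separators.} Given lengths $y\ge0$ and a nonempty set $T$ of \emph{centers}, let $r(v)=d_y(v,T)$. Fix a shortest path forest whose roots are exactly the centers. A \emph{leg} is a path in this forest that starts at a root.

\begin{lemma}\label{lem:sep}
Given $y\ge0$ with $c(y)\le C$, we can find in time $n^{O(q)}$ a set $T\supseteq\Pi$ of at most $\nu$ centers, at most $q$ legs, and a partition $E(H)=E_1\cup E_2$ with the following properties.
\begin{itemize}
\item[(a)] Each $E_i$ has at most $2m/3$ edges, and every vertex incident with both lies on a chosen leg.
\item[(b)] The set $U=\{v:d_y(v,g)<r(g)\text{ for some vertex $g$ on a chosen leg}\}$ contains no center, and $c(y|_{E(U)})\le\eta C$.
\end{itemize}
\end{lemma}
\begin{proof}
Give a vertex $v$ the mass $\sum_{e\ni v}c(e)y_e$. The total mass is at most $2C$. There are $O(n^2)$ distinct open balls in the metric $d_y$. A vertex sampled in proportion to mass hits any given ball of mass above $\eta C/q$ with probability at least $\eta/(2q)$. Hence the greedy algorithm hits all such balls with $O(q\log n/\eta)$ vertices. Let $T$ consist of these vertices, the portals, and one arbitrary vertex.

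If a leg ends at $a$, the open ball of radius $r(a)$ around $a$ contains no center, so its mass is at most $\eta C/q$. It contains the open ball of radius $r(g)$ around each vertex $g$ of the leg, because $d_y(g,a)\le r(a)-r(g)$. Thus (b) holds for any choice of at most $q$ legs.

For (a), embed $H$ and add auxiliary edges until every face has at most three sides. Let $\mathcal D$ be the graph on these faces whose edges are dual to the non-forest edges. It is planar and connected, and by Euler's formula it has $|T|-1$ independent cycles. Repeatedly deleting leaves and suppressing vertices of degree two leaves $O(|T|)$ vertices. So $\mathcal D$ has treewidth $O(\sqrt\nu)$, by the planar separator theorem~\cite{LT79}.

Assign each edge of $H$ to an incident face. By the treewidth bound, there is a set $X$ of $O(\sqrt\nu)$ faces such that each component of $\mathcal D-X$ is assigned at most $m/2$ edges. Find $X$ by exhaustive search. Choose the legs that end at the vertices of the faces in $X$. Group the edges by components of $\mathcal D-X$, with each edge assigned to $X$ forming its own group. Every group has at most $m/2$ edges, so the groups can be combined into two sets of at most $2m/3$ edges.

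Suppose that $v$ lies on no chosen leg. Then no vertex in the subtree rooted at $v$ is incident with a face of $X$. A closed curve running around this subtree visits all faces incident with it. The only forest edge it crosses is the parent edge of $v$, if there is one, and it crosses that edge once. So these faces lie in one component of $\mathcal D-X$, and all edges at $v$ are in one group.
\end{proof}

\paragraph*{Finding the lengths.} We would like to apply Lemma~\ref{lem:sep} with $y=x^*$, which is unknown. We instead compute a short list of substitutes. For a leg $P$, let $P[r]$ be its prefix on the vertices $v$ with $r(v)\le r$.

\begin{lemma}\label{lem:list}
We can compute a list of $\poly(n)$ admissible potentials, each with a separator obtained from Lemma~\ref{lem:sep} for its gradient $y$, such that $c(y)\le C$ always, and for some entry
\begin{equation}\label{eq:good}
c(x^*|_{E(U)})\le4\eta C\qquad\text{and}\qquad\sum_{\text{chosen legs }P}x^*(P[r])\le4qJr\quad\text{for every scale }r.
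\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the polytope of admissible gradients $y$ with $c(y)\le C$ and with $y_e=0$ whenever $c(e)>C$. It contains $x^*$, since $x^*$ is integral. For $y\in\mathcal P$ and its separator, define the linear function
\[\ell_y(x)=\frac12\sum_{e\in E(U),\ c(e)\le C}\frac{c(e)x_e}{\eta C}+\frac1{2qJ}\sum_{P}\sum_r\frac{x(P[r])}{r}.\]
The first sum is empty if $C=0$. We have $\ell_y(y)\le1$, and the coefficients of $\ell_y$ lie in $[0,1/\eta]$. Moreover, $\ell_y(x^*)<2$ implies \eqref{eq:good}.

Let $y^i$ be the point of least Euclidean norm in $\mathcal P\cap\{x:\ell_{y^{i'}}(x)\ge2\text{ for all }i'<i\}$, and stop when this set is empty. Each step is a convex quadratic program and can be solved exactly in polynomial time~\cite{KTK79}. The bit length of the coefficients of $\ell_y$ does not depend on that of $y$.

The function $\ell_{y^i}$ increases by at least $1$ from $y^i$ to $y^{i+1}$, so $\|y^{i+1}-y^i\|_2^2\ge\eta^2/m$. The feasible sets are convex and nested, and therefore
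\[\|y^{i+1}\|_2^2\ge\|y^i\|_2^2+\|y^{i+1}-y^i\|_2^2\ge\|y^i\|_2^2+\eta^2/m.\]
All squared norms are at most $mn^4$, so the process stops after $\poly(n)$ steps. At that point $x^*$ violates one of the added constraints.
\end{proof}

Guess an entry $y=\nabla h_y$ that satisfies \eqref{eq:good}. Below, ``leg'' means a chosen leg of this entry.

\paragraph*{The two subproblems.} A vertex $v$ on a leg is \emph{exact} if $r(v)\le r_0$, and \emph{approximate} otherwise.

By \eqref{eq:good}, at most $4qJr_0$ edges of the prefixes $P[r_0]$ have nonzero $x^*$-value. So we can guess $h^*$ on all exact vertices using $\poly(\log n/\eps)$ bits. Replace the interval of each exact vertex by this single value.

For a scale $r>r_0$, greedily cut each $P[r]$ into vertex-disjoint subpaths of $x^*$-length at most $\eta r/16$. By \eqref{eq:good}, this gives $O(qJ/\eta)$ subpaths per scale. Guess these subpaths and, for each, an integer interval of length $\eta r/16$ that contains its $h^*$-values. For each vertex $g$ on it with $r/2<r(g)\le r$, intersect the interval of $g$ with the guessed one. Now every approximate vertex $g$ has an interval of length at most $\eta r(g)/8$. We call the new intervals \emph{refined}.

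Let $Z$ be the set of edges on the prefixes $P[r_0]$ with $x^*_e=0$. Contract $Z$, and let $H_i$ be the subgraph formed by $E_i\setminus Z$. The subproblem $\cI_i$ on $H_i$ is defined as follows.
\begin{itemize}
\item It uses the refined intervals.
\item Its portals are the images in $H_i$ of the old portals and of the exact vertices. This adds at most $\pi$ portals.
\item We guess its table $L_i(p,p')=\min\{2,d^*_i(p,p')\}$, where $d^*_i$ is $x^*$-distance in $H_i$.
\item Its costs are $(1+\beta)c(e)$ on $E(U)$ and $c(e)$ elsewhere.
\end{itemize}
A cycle of $H_i$ lifts to a cycle of $H$ of the same $x^*$-length. Hence $h^*$ induces a witness for $\cI_i$.

\begin{lemma}\label{lem:compose}
Let $Q$ be a test of $\cI$ that contains no approximate vertex. After $Z$ is contracted, $Q$ contains edge-disjoint tests of $\cI_1$ and $\cI_2$ whose demands sum to at least the demand of $Q$.
\end{lemma}
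\begin{proof}
The image of $Q$ can change between $H_1$ and $H_2$ only at portals. Suppose first that $Q$ joins portals $p$ and $p'$. Their $x^*$-distance is at least $L(p,p')\ge1$, so their images are distinct. Take a path between them in the image of $Q$, and cut it wherever it changes sides. By the triangle inequality, the table entries of the pieces sum to at least $\min\{2,d_{x^*}(p,p')\}\ge L(p,p')$. Keep the pieces with positive entries.

Now let $Q$ be a cycle. It is not contained in $Z$, so its image contains a cycle. If that cycle lies in one $H_i$, we are done. Otherwise it splits at distinct portals $p_1,\dots,p_k$ into $k\ge2$ paths that alternate between the sides. Suppose that their table entries sum to at most $1$. Replace each path by an $x^*$-shortest path on the same side. The resulting closed walk has length at most $1$. Its length is even, because $x^*$ is the gradient of an integral potential. So its length is $0$.

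The edges of $x^*$-length zero form a forest, also after contraction, and all the $p_i$ lie in one tree of it. Color each vertex $v\ne p_1$ of this tree by the side of the first edge on the tree path from $p_1$ to $v$. The first and last paths lie on different sides, so $p_2$ and $p_k$ have different colors. But for $2\le i<k$, the path from $p_i$ to $p_{i+1}$ either avoids $p_1$ or passes through it on two edges of the same side. Hence $p_2,\dots,p_k$ all have the same color, a contradiction.
\end{proof}

\paragraph*{Gluing.} Put $\rho=(1-\eta)^{2(j-1)}$. Recursively compute $\rho$-solutions $(h_i,A_i)$ of the $\cI_i$, and let $N_i$ be the corresponding neighborhoods. Regard $h_i$ as a function on the endpoints of $E_i$ in $H$, equal to $h^*$ on exact vertices. By (S3), $A_i$ and $N_i$ contain no contracted vertex, so they are subsets of $V(H)$. Define $w_e=\nabla h_i(e)$ for $e\in E_i$.

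The potentials $h_1$ and $h_2$ may disagree at approximate vertices. We reconcile them through a reference potential $h'$. Among the potentials that respect the refined intervals, have nonnegative gradient, and meet the full demands of all tests of $\cI$, let $h'$ minimize $c(\nabla h'|_{E(U)})$. This is a linear program with a polynomial-time separation oracle. Since $h^*$ is feasible for it, $y'=\nabla h'$ satisfies $c(y'|_{E(U)})\le4\eta C$.

With $g$ ranging over the approximate vertices, define
\[\theta(v)=\frac\eta2\max\Big\{0,\ \max_g\Big(\frac{r(g)}2-d_y(v,g)\Big)\Big\},\qquad Y=\{v:\theta(v)>0\}.\]
Then $|\nabla\theta|\le\eta y/2$, and $Y\subseteq U$ contains all approximate vertices. For $\xi\in\mathbb R$ and $\theta\ge0$, let
\[\sigma(\xi,\theta)=\min\Big\{1,\max\Big\{0,\frac{\theta-|\xi|}{s}\Big\}\Big\},\qquad\psi(\xi,\theta)=\int_0^\xi\sigma(t,\theta)\,dt.\]
The function $\psi$ is continuously differentiable. We have $\partial_\xi\psi=\sigma$ and $|\partial_\theta\psi|=\sigma(0,\theta)-\sigma(\xi,\theta)\le1$. For an endpoint $v$ of $E_i$, set
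\[\xi_i(v)=h'(v)-h_i(v),\qquad\hat h(v)=h_i(v)+\psi(\xi_i(v),\theta(v)).\]
This does not depend on $i$. At an exact vertex, $\xi_i=0$. At an approximate vertex $g$,
\[\theta(g)-|\xi_i(g)|\ge\frac{\eta r(g)}4-\frac{\eta r(g)}8\ge s,\]
so $\sigma=1$ and $\hat h(g)=h'(g)$. Our candidate is
\[h=(1-\eta)\hat h+\eta h_y,\qquad A=A_1\cup A_2\cup Y.\]

\begin{lemma}\label{lem:glue}
The pair $(h,A)$ is a $(1-\eta)^2\rho$-solution of $\cI$. Its value is at most the sum of the values of $(h_1,A_1)$ and $(h_2,A_2)$, plus $12\beta\eta C$.
\end{lemma}
\begin{proof}
View each edge $e\in E_i$ as a unit segment, and interpolate $\xi_i$ and $\theta$ linearly along it. Then $\sigma=\sigma(\xi_i,\theta)$ becomes a function on the edges. It is continuous at the vertices, by the two cases above. Define
\[\bar z_e=\int_e\big(\sigma y'_e+(1-\sigma)w_e\big)\ge0.\]
The chain rule gives $|\nabla\hat h(e)-\bar z_e|\le|\nabla\theta(e)|\le\eta y_e/2$. If $e\notin E(Y)$, then $\sigma=0$ on $e$ and $\bar z_e=w_e$. Consequently, $z=\nabla h$ satisfies
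\begin{equation}\label{eq:sandwich}
(1-\eta)\bar z+\tfrac\eta2\,y\ \le\ z\ \le\ w+y'|_{E(U)}+2\eta y.
\end{equation}
The value $\hat h(v)$ lies between $h_i(v)$ and $h'(v)$, and $h_y$ is admissible for $\cI$. Thus $h$ is admissible for $\cI$.

\emph{Property (S1).} Let $Q$ be a test with demand $L\le2$. If $y(Q)\ge4/\eta$ or $\bar z(Q)\ge2$, we are done by \eqref{eq:sandwich}. Otherwise, the total variation of $\theta$ along $Q$ is at most $2$. We show that $\sigma$ is then almost constant on $Q$.

Let $[\sigma_0,\sigma_1]$ be the range of $\sigma$ on $Q$. On an edge $e$, the derivative of $\sigma$ has absolute value at most $(|\nabla\theta(e)|+y'_e+w_e)/s$. Also, $\sigma(1-\sigma)(y'_e+w_e)\le\sigma y'_e+(1-\sigma)w_e$. Hence
\[\frac{(\sigma_1-\sigma_0)^2}{6}\le\int_{\sigma_0}^{\sigma_1}t(1-t)\,dt\le\int_Q\sigma(1-\sigma)\,|d\sigma|\le\frac{2+\bar z(Q)}{s}\le\frac4s.\]
So $\sigma_1-\sigma_0\le\eta$.

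Now $\bar z(Q)\ge\sigma_0\,y'(Q)+(1-\sigma_1)\,w(Q)$, and $y'(Q)\ge L$. If $Q$ contains an approximate vertex, then $\sigma_1=1$. If it does not, Lemma~\ref{lem:compose} gives $w(Q)\ge\rho L$. In both cases,
\[\bar z(Q)\ge(\sigma_0+1-\sigma_1)\rho L\ge(1-\eta)\rho L,\]
and \eqref{eq:sandwich} gives (S1).

\emph{Property (S2).} A test that avoids $A$ contains no approximate vertex. By Lemma~\ref{lem:compose}, it contains a test of some $\cI_i$ that avoids $A_i$, and hence an edge with $w_e\ge\rho$. This edge is not in $E(Y)$, so $z_e\ge(1-\eta)\rho$.

\emph{Property (S3).} Let $N=\{v:d_z(v,A)\le(1-\eta)^2\rho R\}$. We claim that each $v\in N$ either lies in $U$, or lies in some $N_i$ and on no leg.

If $d_z(v,Y)\le R$, then \eqref{eq:sandwich} gives $d_y(v,Y)\le2R/\eta\le r_0/2$. So $d_y(v,g)<r(g)/2+r_0/2<r(g)$ for some approximate $g$, and $v\in U$.

Otherwise, a shortest path from $A$ to $v$ avoids $Y$ and starts in some $A_i$. On its edges $z\ge(1-\eta)w$, so its $w$-length is at most $\rho R$. It contains no approximate vertex. The first exact vertex on it would be a portal of $\cI_i$ in $N_i$, so it contains no exact vertex either. It therefore stays in $H_i$, and the claim follows.

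All portals of $\cI$ are centers, and $U$ contains no center. A portal of $\cI$ in $H_i$ is a portal of $\cI_i$, so it is not in $N_i$. This proves (S3).

\emph{Value.} By the claim, each edge of $E(N)$ lies in $E(U)$, or is an edge of some $H_i$ incident with $N_i$. By \eqref{eq:sandwich}, the value is at most
\[c(w)+\beta c(w|_{E(U)})+\beta\sum_{i}c(w|_{E_i\cap E(N_i)})+(1+\beta)\big(c(y'|_{E(U)})+2\eta c(y)\big).\]
By the choice of costs in $\cI_i$, the first three terms are at most the sum of the two recursive values. The last term is at most $6(1+\beta)\eta C\le12\beta\eta C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Both $\cI_i$ satisfy the size bounds for $j-1$. By \eqref{eq:good}, their witnesses have total cost $C+\beta c(x^*|_{E(U)})\le(1+4\beta\eta)C$. By induction and Lemma~\ref{lem:glue}, the correct guesses give a $(1-\eta)^{2j}$-solution of value at most
\[(1+16\beta\eta)^{j-1}(1+4\beta\eta)C+12\beta\eta C\le(1+16\beta\eta)^jC.\qedhere\]
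\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:rec} with $j=\Delta$ to $H=G^*$, with all intervals equal to $[0,n^2]$ and no portals. An optimal tour gives a witness. We obtain a $\rho$-solution $(h,A)$ with $\rho\ge1-2\eta\Delta\ge1-\eps$, of value at most $e^{16\beta\eta\Delta}\OPT\le(1+\eps)\OPT$.

The circulation $\nabla h/\rho$ and the set $A$ satisfy (R1) and (R2). Their set $N$ in Theorem~\ref{thm:round} is exactly the set $N$ of the solution. We therefore get a tour of cost at most $(1+13\eps)(1+\eps)\OPT/\rho=(1+O(\eps))\OPT$. Dividing $\eps$ by a constant gives the stated ratio.

It remains to bound the time. Costs grow by at most a factor $1+\beta$ per level, so $C$ has $\poly(\log n/\eps)$ bits. The same bound holds for the list index, the exact values, the intervals, and the two tables. We discard guesses that exceed the stated bounds or make a linear program infeasible. Each call thus makes $2^{\poly(\log n/\eps)}$ recursive calls, and the depth is $O(\log n)$.

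Finally, $h(v)$ is a piecewise quadratic function of one recursive value and of numbers of polynomial bit length. Bit lengths therefore grow by a constant factor plus a polynomial term per level, and they remain polynomial. Randomness is used only in Lemma~\ref{lem:hier}, where it affects only the running time.
\end{proof}

\section{Discussion and Open Problems}

We have shown that planar ATSP has a quasi-polynomial time approximation scheme. Several questions remain.

\begin{enumerate}
\item \textbf{Polynomial time.} Does planar ATSP have a PTAS? Our recursion guesses polylogarithmically many values at each of $O(\log n)$ levels. The factor $\beta$ in Theorem~\ref{thm:round} is a second source of logarithms.

\item \textbf{Visiting a subset.} Our proof assumes that every vertex must be visited. In particular, Lemma~\ref{lem:compose} uses the fact that the edges unused by a tour form a forest in the dual. This fails when only a set of terminals must be visited.

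\item \textbf{Beyond the plane.} On a surface of positive genus, a circulation need not be a gradient. It would be interesting to extend Theorem~\ref{thm:main} to bounded-genus and minor-free digraphs.
\end{enumerate}

\end{document}
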